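\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bG}{{\bf G}}
\newcommand{\bH}{{\bf H}}
\newcommand{\bT}{{\bf T}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\fj}{\mathfrak j}
\newcommand{\sB}{\mathscr B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sG}{\mathsf G}
\newcommand{\sD}{\mathsf D}
\newcommand{\tG}{\widetilde G}
\newcommand{\scn}{{\rm sc}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}

\title{Constructing All Supercuspidal Representations\\ in Residual Characteristic at Least Five}
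\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hakim's form of Yu's construction is extended to inducing data that need not be tame. The resulting list of supercuspidal representations is complete and without repetition for every connected reductive group over a nonarchimedean local field of residual characteristic $p\ge5$. In particular, the compact induction conjecture holds for $p\ge 5$. Groups of classical type and of type $F_4$ are also treated when $p=3$, except for wildly ramified triality forms.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper classifies the irreducible supercuspidal complex representations of an arbitrary connected reductive group $G$ over a nonarchimedean local field of residual characteristic $p\ge5$. Each one is compactly induced from an explicitly constructed representation of the stabilizer of a point in the building, and the inducing pair is unique up to conjugacy among the pairs we construct. This proves the compact induction conjecture (see \cite[Conjecture 1.1]{JW}) for $p\ge5$.

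Our point of departure is Hakim's version \cite{H} of Yu's construction \cite{Yu}. Its input is a representation $\rho$ of a vertex stabilizer $H_x$ in a tame twisted Levi subgroup $H$. Besides inducing irreducibly to $H$, the representation $\rho$ must be scalar on $H_{x,0+}$, trivial on the part of $H_{x,0+}$ that comes from the simply connected cover, and subject to Yu's condition {\bf GE2}. We drop these three requirements. Our $\rho$ may be wild, and the minimal $K$-type that it contains need not be central in $H$.

The tame theory has advanced considerably since \cite{H}. Fintzen \cite{F2} repaired the proof of irreducibility, and Fintzen, Kaletha and Spice \cite{FKS} found the quadratic twist that restores Yu's intertwining statements. Fintzen and Schwein \cite{FS} removed {\bf GE2} and allowed $p=2$. Further constructions appear in \cite{Tak,LNY,FK}. The best general exhaustion theorem is that of Fintzen \cite{F1}, which improves Kim's \cite{Kim}. It requires that $G$ be tame and that $p$ not divide the order of the Weyl group. Outside that range, compact induction was known for ${\rm GL}_m$ over a division algebra \cite{BK,SS}, for ${\rm SL}_n$ \cite{BK2}, for unitary, symplectic and special orthogonal groups and their quaternionic forms when $p$ is odd \cite{St,Sk}, and in relative rank one \cite{W}.

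To our knowledge, the new cases include $E_6$ for $p=5$, $E_7$ and $E_8$ for $p=5,7$, $F_4$ for $p=3$, and spin groups of large rank for odd $p$. The theory of types for general linear and unitary groups is an input to our proof. The other known exhaustion theorems in positive depth are not used.

The method is a descent. A minimal $K$-type of a supercuspidal representation determines a tame reductive subgroup $H$ of maximal rank. Apart from one degenerate case that is handled directly, $H$ is proper, and we produce a supercuspidal representation of $H$. We repeat this on each simple factor of $H$ until we reach depth zero or type $A$. Thus the wild part of a representation is left to groups of type $A$.

Several ingredients are borrowed. Descent along minimal $K$-types goes back to Howe and Moy \cite{HM} and is the strategy of \cite{F1}. For central minimal $K$-types, Dat and Fintzen \cite{DF} carry out a reduction to depth zero using Heisenberg--Weil coefficient systems on the building. Our \S\ref{sec:descent} is a noncentral counterpart, and it uses idempotents along geodesics in the manner of Meyer and Solleveld \cite{MS}. The quadratic character of \cite{FKS} is not available for noncentral types, so we realize all the finite Heisenberg representations inside Heisenberg representations over the local field. The same $p$-adic symplectic space, with its weight decomposition, is used in the central case by Fintzen and Kaletha \cite{FK}. The graded Lie algebra of \S\ref{sec:HZ} and the treatment of the degenerate case follow Reeder and Yu \cite{RY}.

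We do not prove the conjecture in full. The case $p=2$ remains open here, as does $p=3$ for types $G_2$, $E_6$, $E_7$, $E_8$ and wild triality forms.

The construction is described without proofs in \S\ref{sec:construction}, and the main result is Theorem \ref{main}. The proofs occupy \S\ref{sec:details}. In \S\ref{sec:Yu} we compare the construction with Yu's and indicate what fails in the excluded cases.

\section{The construction}\label{sec:construction}

\subsection{Basic notations}

Let $F$ be a nonarchimedean local field, of any characteristic, whose residual characteristic $p$ is odd. Its valuation $v$ is extended to an algebraic closure. Fix a character $\psi$ of $F$ that is trivial on the maximal ideal but not on the ring of integers $\mathfrak O_F$. Representations are smooth and complex, and $\ind$ is compact induction.

Let $\bG$ be a connected reductive $F$-group, with $G=\bG(F)$, Lie algebra $\g$ and reduced building $\sB(\bG)$. The stabilizer of $x\in\sB(\bG)$ is $G_x$. The Moy--Prasad filtrations are $G_{x,t}$ and $\g_{x,t}$, and $G_{x,t:t'}=G_{x,t}/G_{x,t'}$. For a subspace $\mathfrak a\subset \g$ we put $\mathfrak a_{x,t}=\mathfrak a\cap\g_{x,t}$.

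A group is {\bf tame} if it splits over a tamely ramified extension. We say {\bf simple} for ``absolutely almost simple and simply connected.'' The simply connected cover of the derived group is
$$\bG_\scn=\prod_i{\rm Res}_{F_i/F}\,\bG_i,$$
with $\bG_i$ simple over $F_i$. We assume throughout:
\begin{itemize}
\item[\bf (H)] Either $p\ge5$, or $p=3$ and each $\bG_i$ is tame and of type $A$, $B$, $C$, $D$ or $F_4$.
\end{itemize}
A simple group is automatically tame unless $p=3$ and it is a triality form of $D_4$. So all the $\bG_i$ are tame, although $\bG$ need not be.

For tame groups we use the following standard facts \cite{Ad,Yu,KP}.
\begin{itemize}
\item[(T1)] If $E/F$ is a tame Galois extension, then the building, the Lie algebra filtrations and the group filtrations of positive depth over $F$ are the Galois fixed points of those over $E$.
\item[(T2)] Any two points lie in the apartment, over its splitting field, of a tame maximal $F$-torus.
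\item[(T3)] Given $x$ and $t>0$, we have $G_{x,t+}\subset G_{y,t+}\subset G_{y,t}\subset G_{x,t}$ for all $y$ close to $x$. The same holds for $\g$ and any real $t$, and the first inclusion also holds for $t=0$.
\item[(T4)] If $z$ lies on the segment $[x,y]$ and $t\ge0$, then $G_{z,t+}\subset G_{y,t+}G_{x,t+}$. This comes from the Iwahori decomposition in the direction of $y-x$.
\end{itemize}

\subsection{The inducing data}\label{sec:data}

A {\bf pair} for $\bG$ is a point $x\in\sB(\bG)$ together with an irreducible representation $\tau$ of $G_x$. We define permissible pairs by recursion on the dimensions of the $\bG_i$. The word is borrowed from \cite{H}, with a different meaning. Write $x=(x_i)$ in $\sB(\bG)=\prod\sB(\bG_i)$.

\begin{definition}\label{def:general}
A pair $(x,\tau)$ is {\bf permissible} if the pullback of $\tau$ to $G_{\scn,x}=\prod G_{i,x_i}$ has an irreducible constituent $\boxtimes\,\tau_i$ such that each $(x_i,\tau_i)$ is permissible for $\bG_i$.
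\end{definition}

It remains to treat simple groups. A simple group of type $A$ is ${\rm SL}_m(\Delta)$ for a division algebra $\Delta$, or the special unitary group of a hermitian space of dimension at least three over a quadratic extension. Let $\tG$ be ${\rm GL}_m(\Delta)$ or the unitary group, respectively. By a {\bf type} we mean an extended maximal simple type in the first case \cite{BK,MiS} and a cuspidal type in the second \cite{St,KSS}.

Given a type $(\cJ,\lambda)$, let $d(\lambda)$ be the least depth of a twist of $\ind_\cJ^{\tG}\lambda$ by a character of $\tG/G$. The set
$$\{y\in\sB(\bG)\ :\ \cJ\text{ fixes }y\text{ and }G_{y,d(\lambda)+}\subset\ker\lambda\}$$
is nonempty, bounded, closed and convex (\S\ref{sec:typeA}). Let $x_\lambda$ be its circumcenter.

\begin{definition}\label{def:A}
For simple $\bG$ of type $A$, a pair $(x,\tau)$ is {\bf permissible} if there is a type $(\cJ,\lambda)$ such that $x=x_\lambda$ and $\tau$ occurs in $\ind_\cJ^{\tG_x}\lambda$.
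\end{definition}

\subsection{The subgroup $\bH$}\label{sec:H}

From here through Definition \ref{def:simple}, $\bG$ is simple and not of type $A$. By (H), $p$ divides neither the order of the center nor the ratio of the squared root lengths. The invariant form on the Chevalley algebra that gives short coroots squared length $2$ is therefore perfect over $\mathbb Z_{(p)}$. It descends to a form $\langle\ ,\ \rangle$ on $\g$, and the annihilator of $\g_{x,t}$ under $\psi\langle\ ,\ \rangle$ is $\g_{x,(-t)+}$.

Fix $r>0$ and put $s=r/2$. Lemma \ref{log} provides a canonical bijection
$$\log_x:G_{x,s:r+}\to\g_{x,s:r+}.$$
Each $Z\in\g_{x,-r}$ defines a character $\chi_Z=\psi\langle Z,\log_x(\cdot)\rangle$ of $G_{x,s+}$, and every character of $G_{x,s+:r+}$ has this form. We call $Z$ {\bf nondegenerate} at $x$ if the coset $Z+\g_{x,(-r)+}$ meets $\g_{y,(-r)+}$ for no $y$.

The eigenvalues of $\ad Z$ have valuation at least $-r$. Let $\h_Z$ be the sum of the generalized eigenspaces whose eigenvalues have valuation greater than $-r$. Let $\bH_Z$ be the identity component of the normalizer of $\h_Z$. By Lemma \ref{HZ}, this is a tame reductive subgroup of maximal rank with Lie algebra $\h_Z$. It need not be a twisted Levi subgroup.

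Let $\bH$ be any tame connected reductive subgroup of maximal rank, and put $\n=\h^\perp$. Let $\sB_\bH$ be the set of points of $\sB(\bG)$ that lie, over a tame extension, in the apartment of a split maximal torus of $\bH$. This is a convex copy of the extended building of $\bH$. For $x\in\sB_\bH$ we have $\g_{x,t}=\h_{x,t}\oplus\n_{x,t}$, and $H\cap G_{x,t}=H_{x,t}$ when $t>0$. If the center of $\bH$ is anisotropic, then $\sB_\bH=\sB(\bH)$.

Now suppose $\bH$ is one of the groups $\bH_Z$. For $x\in\sB_\bH$, a coset $C\in\h_{x,-r:(-r)+}$ is {\bf generic} if $\bH_Z=\bH$ for one, and hence every, $Z\in C$. Let $\Xi_x$ be the set of generic cosets.

\subsection{The inducing subgroup $K$}

For $x\in\sB_\bH$, let $J_x\supset J_{x,+}\supset J_{x,++}$ be the preimages under $\log_x$ of the classes represented by
$$\fj_x=\h_{x,r}+\n_{x,s},\qquad \fj_{x,+}=\h_{x,r}+\n_{x,s+},\qquad \fj_{x,++}=\h_{x,r+}+\n_{x,s+}.$$
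These are groups normalized by $H_x$. For $C\in\Xi_x$, the restriction of $\chi_Z$ to $J_{x,+}$ is the same for all $Z\in C$, and we call it $\chi_C$. Let $H_{x,C}$ be the stabilizer of $C$ in $H_x$, and put
$$K=H_{x,C}J_x.$$
There is a unique irreducible representation $\eta_{x,C}$ of $J_x$ that contains $\chi_C$. In \S\ref{sec:Heis} we construct a representation $\omega$ of $H_{x,C}$ on the same space. It is trivial on $H_{x,0+}$ and satisfies
$$\omega(h)\eta_{x,C}(j)\omega(h)^{-1}=\eta_{x,C}(hjh^{-1}).$$

\subsection{The construction}

A {\bf generic datum} of depth $r$ is a tuple $(\bH,x,C,\rho)$. Here $\bH\ne\bG$ is one of the groups $\bH_Z$ and has anisotropic center, $x\in\sB_\bH$, $C\in\Xi_x$, and $\rho$ is an irreducible representation of $H_x$ that contains $\chi_C|H_{x,r}$.

By Clifford theory, the $\chi_C$-eigenspace $\rho_C$ is an irreducible representation of $H_{x,C}$ that induces $\rho$. Since $H\cap J_x=H_{x,r}$, the formula
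$$\kappa(hj)=\rho_C(h)\otimes\omega(h)\eta_{x,C}(j),\qquad h\in H_{x,C},\ j\in J_x,$$
defines an irreducible representation $\kappa=\kappa(\rho)$ of $K$.

\begin{definition}\label{def:simple}
For simple $\bG$ not of type $A$, a pair $(x,\tau)$ is {\bf permissible} in each of the following cases.
\begin{itemize}
\item[(a)] The point $x$ is a vertex, and $\tau$ is inflated from a cuspidal representation of $G_{x,0:0+}$.
\item[(b)] For some $r>0$, $\tau$ contains $\chi_Z|G_{x,r}$, where $Z\in\g_{x,-r}$ is nondegenerate at $x$ and $\bH_Z=\bG$.
\item[(c)] The restriction $\tau|K$ contains $\kappa(\rho)$ for a generic datum $(\bH,x,C,\rho)$ such that $(x,\rho)$ is permissible for $\bH$.
\end{itemize}
\end{definition}

The simple factors of $\bH$ have smaller dimension than $\bG$ and satisfy (H), so the recursion terminates.

\begin{theorem}\label{main}
Let $\bG$ be a connected reductive $F$-group satisfying {\rm(H)}.
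\begin{itemize}
\item[{\rm(1)}] If $(x,\tau)$ is permissible, then $\pi(x,\tau)=\ind_{G_x}^G\tau$ is irreducible and supercuspidal.
\item[{\rm(2)}] Every irreducible supercuspidal representation of $G$ is isomorphic to some $\pi(x,\tau)$.
\item[{\rm(3)}] Two permissible pairs give isomorphic representations if and only if they are $G$-conjugate.
\item[{\rm(4)}] Suppose $\bG$ is simple and not of type $A$. For a generic datum with $(x,\rho)$ permissible, $\pi(\rho)=\ind_K^G\kappa(\rho)$ is a finite direct sum of irreducible supercuspidal representations. If the type of $\bG$ and the prime $p$ are not $(F_4,3)$ or $(E_8,5)$, then $\pi(\rho)$ is irreducible, and every irreducible supercuspidal representation of positive depth is some $\pi(\rho)$.
\end{itemize}
\end{theorem}

\begin{proof}
We prove four statements together.
\begin{itemize}
\item[(P1)] Permissibility is independent of all auxiliary choices. It is preserved by isomorphisms of groups, including those that are semilinear over an isomorphism of local fields.
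\item[(P2)] If $(x,\tau)$ and $(y,\tau')$ are permissible and $\Hom_{G_x\cap G_y}(\tau,\tau')\ne0$, then $x=y$.
\item[(P3)] Every irreducible supercuspidal representation contains a permissible pair.
\item[(P4)] Suppose $\bG$ is tame, $(x,\tau)$ is permissible and $t\ge0$. If $\tau$ has a nonzero vector fixed by $G_x\cap G_{y,t+}$ for some $y$, then $\tau$ is trivial on $G_{x,t+}$.
\end{itemize}
Lemma \ref{factors} reduces these to simple groups, and Lemma \ref{typeA} proves them in type $A$. For the other simple groups, Lemmas \ref{P124} and \ref{P3} prove them by induction on the dimension, over all local fields of residual characteristic $p$.

By (P1) and (P2), only elements of $G_x$ intertwine $\tau$, so Mackey's criterion gives (1). Then (P3) and Frobenius reciprocity give (2). If $\pi(x,\tau)\cong\pi(y,\tau')$, then $\Hom_{G_x\cap G_{gy}}(\tau,{}^g\tau')\ne0$ for some $g\in G$. By (P2) we have $gy=x$, and so ${}^g\tau'\cong\tau$. This gives (3).

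The first claim of (4) follows by inducing in stages through $G_x$. Outside the two exceptional cases, $p$ is good for $\bG$. Then $\pi(\rho)$ is irreducible by Lemma \ref{irred}, and case (b) does not occur by Lemma \ref{isolated}.
\end{proof}

\begin{corollary}
If $p\ge5$, then every irreducible supercuspidal representation of every connected reductive $F$-group is compactly induced from an open subgroup that is compact modulo the center.
\end{corollary}

\section{Technical details}\label{sec:details}

Except in \S\ref{sec:factors} and \S\ref{sec:typeA}, the group $\bG$ is simple and not of type $A$.

\subsection{Logarithms}

Let $k$ be an algebraic closure of the residue field. Let $\sG$ be the split simple $k$-group of the same type as $\bG$, with Lie algebra $\bar\g$. This algebra is perfect and has a nondegenerate invariant form, so its center is zero. Consequently $Y\in\g_{x,t}$ if and only if $\ad Y$ raises depth at $x$ by at least $t$.

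\begin{lemma}\label{log}
For $g\in G_{x,s}$ there is a unique class $Y=\log_xg$ in $\g_{x,s:r+}$ such that
$$\Ad g\equiv1+\ad Y+\tfrac12(\ad Y)^2$$
modulo endomorphisms that raise depth by more than $r$.
\begin{itemize}
\item[{\rm(1)}] The map $\log_x$ is an isomorphism from $G_{x,s:r+}$ to $\g_{x,s:r+}$ with the product $Y*Y'=Y+Y'+\frac12[Y,Y']$. For $s\le t\le r$ it lifts the Moy--Prasad isomorphism in depth $t$. If $x\in\sB_\bH$, it matches $H_{x,t}$ with $\h_{x,t}$.
\item[{\rm(2)}] For each $g\in G_{x,s}\cap G_{y,s}$, some $Y\in\g_{x,s}\cap\g_{y,s}$ represents both $\log_xg$ and $\log_yg$. Every $Y\in\g_{x,s}\cap\g_{y,s}$ arises in this way.
\end{itemize}
\end{lemma}

\begin{proof}
Uniqueness holds because $\ad Y\equiv\frac12(\Ad g-\Ad g^{-1})$.

Choose a torus $\bT$ as in (T2), with splitting field $E$. The group $P=\bG(E)_{x,s}\cap\bG(E)_{y,s}$ is the product of its intersections with $\bT(E)$ and the root groups. For a root element $x_a(u)$ take $Y=uX_a$. For $\lambda(1+u)$, with $\lambda$ a cocharacter, take $Y=(u-u^2/2)\,d\lambda(1)$. These choices work at both $x$ and $y$. Multiplying the congruences for two elements gives the congruence for their product, with $Y*Y'$.

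Let $\mathfrak p=\g(E)_{x,s}\cap\g(E)_{y,s}$, and define $P_+$ and $\mathfrak p_+$ similarly in depth $r+$. We have obtained an injective homomorphism $P/P_+\to(\mathfrak p/\mathfrak p_+,*)$. To see that it is onto, lift the torus and root components of a given $Y$ and multiply the lifts. The error has depth at least $r$ at both points, and repeating the procedure removes it.

The isomorphism is Galois equivariant. Since $E/F$ is tame, the first Galois cohomology of $P_+$ and of $\mathfrak p_+$ is trivial \cite[\S2]{Yu}. Taking fixed points gives (2). The case $x=y$, with $\bT\subset\bH$ for the last claim, gives (1).
\end{proof}

By (2), the logarithms at two points can be used interchangeably on intersections. In particular, let $\mathfrak a$ be a lattice between $\g_{x,r+}$ and $\g_{x,s+}$, and let $\mathfrak a'$ be such a lattice for $y$. Let $Z\in\g_{x,-r}$ and $Z'\in\g_{y,-r}$. If $\chi_Z$ and $\chi_{Z'}$ agree on $\log_x^{-1}\mathfrak a\cap\log_y^{-1}\mathfrak a'$, then $Z-Z'$ annihilates $\mathfrak a\cap\mathfrak a'$. Writing $\mathfrak a^\bullet$ for the annihilator under $\psi\langle\ ,\ \rangle$, we get
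\begin{equation}\label{meet}
(Z+\mathfrak a^\bullet)\cap(Z'+\mathfrak a'^\bullet)\ne\emptyset.
\end{equation}

\begin{lemma}\label{conj}
Let $x\in\sB_\bH$ and $Z\in\h_{x,-r}$, and suppose $\ad Z$ maps $\n_{x,t}$ onto $\n_{x,t-r}$ for all $t$. For $t>0$, every element of $Z+\h_{x,(-r)+}+\n_{x,t-r}$ is conjugate under $G_{x,t}$ to an element of $Z+\h_{x,(-r)+}$. For $t=s$ the conjugating element may be taken in $J_x$.
\end{lemma}

\begin{proof}
Let $Y$ be the $\n$-component of the element, and choose $U\in\n_{x,t}$ with $[U,Z]=-Y$. Choose $g\in G_{x,t}$ corresponding to $U$ in $G_{x,t:t+}$. If $t\ge s$, we may take $g\in J_x$. Modulo $\g_{x,(t-r)+}$, conjugation by $g$ adds $[U,Z]$. So it moves our element into $Z+\h_{x,(-r)+}+\n_{x,(t-r)+}$. Iterate and pass to the limit.
\end{proof}

\subsection{The subgroups $\bH_Z$}\label{sec:HZ}

We recall the graded Lie algebra at a point $x$; compare \cite{RY}. Let $E/F$ be a tame Galois extension with uniformizer $\varpi$. Let $\bT$ be a split maximal torus of $\bG_E$ whose apartment contains $x$. Choose a Chevalley basis and an origin $o$ such that $uX_a$ has depth $v(u)+a(x-o)$ at $x$.

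In $\bigoplus_t\g(E)_{x,t:t+}$, identify each element with its product by $\varpi$, and extend scalars to $k$. The result is $\bar\g$, graded by $\mathbb R/v(E^\times)$, with the root space of $a$ in degree $a(x-o)$. The grading comes from a subgroup scheme $\sD$ of the maximal torus $\mathsf T\subset\sG$. Its character group is the image of
$$X^*(\bT)\to\mathbb R/v(E^\times),\qquad \chi\mapsto\chi(x-o).$$
After a tame extension of $E$, the torsion of this image is a $p$-group. We always make this extension, so that $\sD$ is connected. It may be nonreduced.

The group $\sG_0=Z_\sG(\sD)^\circ$ is generated by $\mathsf T$ and the root groups of degree zero. Hence each element of $\sG_0(k)$ acts on $\bar\g$ like some element of $\bG(E)_{x,0}$, after an unramified extension of $E$. An element $Z\in\g_{x,-r}$ has a homogeneous image $\bar Z\in\bar\g$ of degree $-r$. We have $\h_Z=\g$ if and only if $\ad\bar Z$ is nilpotent.

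\begin{lemma}\label{torus}
A connected diagonalizable subgroup scheme $\sD$ of a smooth affine $k$-group $\mathsf N$ lies in a maximal torus.
\end{lemma}

\begin{proof}
The group $Z_{\mathsf N}(\sD)^\circ$ is smooth \cite[A.8.10]{CGP}, and it contains $\sD$ in its center. So $\sD$ lies in a Cartan subgroup of it. That subgroup is the product of a torus and a unipotent group, and $\sD$ projects trivially to the second factor.
\end{proof}

\begin{lemma}\label{HZ}
Let $Z\in\g_{x,-r}$ and $\bH=\bH_Z$.
\begin{itemize}
\item[{\rm(1)}] The group $\bH$ is a tame reductive $F$-subgroup of maximal rank with Lie algebra $\h_Z$, and $x\in\sB_\bH$.
\item[{\rm(2)}] We have $Z\in\h$, and $\ad Z$ maps $\n_{x,t}$ onto $\n_{x,t-r}$ for all $t$.
\item[{\rm(3)}] If $Z'\in Z+\h_{x,(-r)+}$, then $\bH_{Z'}=\bH$.
\item[{\rm(4)}] Let $\Psi\subset\Phi$ be the root systems of $\bH$ and $\bG$. If $a\in\Phi-\Psi$, then $2a\notin\mathbb Z\Psi$.
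\end{itemize}
\end{lemma}

\begin{proof}
Let $\bar Z_s$ be the semisimple part of $\bar Z$. The group $\mathsf H=Z_\sG(\bar Z_s)^\circ$ is reductive of maximal rank, and its Lie algebra is $\bar\h=\ker\ad\bar Z_s$ \cite[9.1, 11.8, 13.19]{Bo}. This space is the kernel of a high power of $\ad\bar Z$, so it is graded.

Since $\bar Z\in\bar\h$ acts invertibly on $\bar\g/\bar\h$, the subalgebra $\bar\h$ is its own normalizer in $\bar\g$. The normalizer of $\bar\h$ in $\sG$ is therefore a smooth group scheme with identity component $\mathsf H$. It contains the connected group scheme $\sD$, so $\sD\subset\mathsf H$.

By Lemma \ref{torus}, $\sD$ lies in a maximal torus of $\mathsf H$. That torus lies in $\sG_0$ and is conjugate there to $\mathsf T$. After replacing $\bT$ by a $\bG(E)_{x,0}$-conjugate, we may assume $\mathsf T\subset\mathsf H$. Then $\bar Z_s\in{\rm Lie}(\mathsf T)$, and the root system of $\mathsf H$ is
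$$\Psi=\{a\in\Phi: da(\bar Z_s)=0\}.$$
This set is closed and symmetric. It satisfies (4) because $p$ is odd.

Let $\bH'\supset\bT$ be the reductive $E$-subgroup with root system $\Psi$, and write $\g(E)=\h'\oplus\n'$. Then $Z\in\h'_{x,-r}+\n'_{x,(-r)+}$. By Lemma \ref{conj} over $E$, a further conjugation of $\bT$ by $\bG(E)_{x,0+}$ achieves $Z\in\h'$.

Now $\ad\bar Z$ is nilpotent on the graded space of $\h'$ and invertible on that of $\n'$. So the eigenvalues of $\ad Z$ have valuation greater than $-r$ on $\h'$, and equal to $-r$ on $\n'$. Hence $\h'=\h_Z\otimes E$. The space $\h_Z$ is defined over $F$, by the slope factorization of the characteristic polynomial of $\ad Z$. As above, the normalizer of $\h'$ is smooth with identity component $\bH'$. Thus $\bH_E=\bH'$, which gives (1) and (2). Statement (3) follows because $Z'\in\h$ and $\bar Z'=\bar Z$.
\end{proof}

\begin{lemma}\label{isolated}
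Suppose $Z\in\g_{x,-r}$ is nondegenerate at $x$ and $\bH_Z=\bG$. Then $x$ is the only point $y$ with $Z\in\g_{y,-r}$. Moreover, $p$ is bad for $\bG$.
\end{lemma}

\begin{proof}
We first prove a claim. Suppose $Z\in\g_{z,-r}$ and $\bH_Z=\bG$. Suppose that the image $\bar Z$ at $z$ lies in the Lie algebra $\bar{\mathfrak l}$ of a Levi subgroup $\mathsf L\supset\mathsf T$ for which $p$ is good. Then $Z\in\g_{w,(-r)+}$ for some $w\in\sB(\bG)$.

We may assume $\bar Z\ne0$. Since $\bar\g$ has zero center, $\bar Z$ is nilpotent. The derived group of $\mathsf L$ is simply connected, and the invariant form is nondegenerate on $\bar{\mathfrak l}$. Under these hypotheses the centralizer of $\bar Z$ in $\mathsf L$ is smooth, and the orbit of $\bar Z$ contains $k^\times\bar Z$ \cite[2.9, 2.10]{J}. It follows that
$$\mathsf N=\{(g,c)\in\mathsf L\times\mathbb G_m:\Ad(g)\bar Z=c\bar Z\}$$
is smooth and maps onto $\mathbb G_m$.

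Since $\bar Z$ is homogeneous, $\sD$ embeds in $\mathsf N$. By Lemma \ref{torus} it lies in a maximal torus of $\mathsf N$, and that torus also maps onto $\mathbb G_m$. So there is a cocharacter $\lambda$ of $\sG_0$ for which $\bar Z$ has positive weight.

After conjugating $\bT$, we may assume that $\lambda$ is a cocharacter of $\mathsf T$. Then $Z$ has depth greater than $-r$ at $z+\epsilon\lambda$, for small $\epsilon>0$. So for some $t>-r$, the set of points $w$ in the building over $E$ with $Z\in\g(E)_{w,t}$ is nonempty. It is closed, convex and Galois stable, and hence contains a Galois fixed point. The claim follows from (T1).

If $p$ is good for $\bG$, the claim with $z=x$ and $\mathsf L=\sG$ contradicts nondegeneracy.

Now suppose $Z\in\g_{y,-r}$ with $y\ne x$. Take an apartment containing $x$ and $y$, and let $z$ be the midpoint of $[x,y]$. The depth of each root component of $Z$ is an affine function on this segment, and it is at least $-r$ at both ends. At $z$ it can equal $-r$ only for roots with $a(y-x)=0$. These roots define a proper Levi subgroup $\mathsf L$. Under (H), $p$ is good for every proper Levi subgroup, so the claim again gives a contradiction.
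\end{proof}

\subsection{Weil representations over $F$}\label{sec:Weil}

Through \S\ref{sec:descent}, fix $r$ and a proper subgroup $\bH$ of the form $\bH_Z$.

Over a separable closure, $\n$ is a sum of weight spaces $\n_\gamma$ for the scheme-theoretic center of $\bH$, whose character group is $X^*(\bT)/\mathbb Z\Psi$. By Lemma \ref{HZ}(4), every weight satisfies $\gamma\ne-\gamma$. Let $F_\gamma$ be the field of definition of $\gamma$. Let $\cA$ be the algebra of $F$-endomorphisms of $\n$ that preserve every $\n_\gamma$. It contains the restrictions of $\Ad(H)$ and $\ad(\h)$. For $x\in\sB_\bH$, let $\cA_x^+$ be the pro-$p$ group of elements $u\in\cA$ such that $u-1$ strictly raises depth at $x$.

Consider symplectic forms $b$ on $\n$ that pair $\n_\gamma$ only with $\n_{-\gamma}$. The group $\cA^\times$ acts on them, with $u$ an isometry from $b$ to $ub$. The Heisenberg group of $b$ is $\n\times F$ with the product
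$$(Y,c)(Y',c')=(Y+Y',\,c+c'+\tfrac12b(Y,Y')).$$
Let $\Omega_b$ be its irreducible smooth representation with central character $\psi$.

If $Z$ belongs to a generic coset at $x$, then
$$b_Z(Y,Y')=\langle Z,[Y,Y']\rangle=\langle[Z,Y],Y'\rangle$$
is such a form. Put $L_x=\n_{x,s}$ and $L_{x,+}=\n_{x,s+}$. By Lemma \ref{HZ}(2), these lattices are each other's annihilators under $\psi\circ b_Z$. Let $\eta_{x,Z}$ be the space of $L_{x,+}$-fixed vectors in $\Omega_{b_Z}$. It is irreducible under $L_x\times F$. The decomposition of $\Omega_{b_Z}$ into $L_{x,+}$-eigenspaces is the lattice model
\begin{equation}\label{lattice}
\Omega_{b_Z}=\bigoplus_{Y\in\n/L_x}(Y,0)\,\eta_{x,Z}.
\end{equation}

\begin{lemma}\label{Weil}
There is a system of operators $\Omega(u):\Omega_b\to\Omega_{ub}$, for $u\in\cA^\times$ and all $b$, with these properties.
\begin{itemize}
\item[{\rm(1)}] The operator $\Omega(u)$ carries the action of $(Y,c)$ to that of $(uY,c)$, and $\Omega(uu')=\Omega(u)\Omega(u')$.
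\item[{\rm(2)}] If $u\in\cA_x^+$ fixes $b_Z$, then $\Omega(u)$ is the identity on $\eta_{x,Z}$.
\end{itemize}
The proof singles out a canonical class of such systems, called normalized. On the stabilizer of a given $b$, two normalized systems differ by a character $\prod\xi_\gamma\circ\det_\gamma$, where $\det_\gamma$ is the determinant on $\n_\gamma$ and $\xi_\gamma$ is a tamely ramified character of $F_\gamma^\times$.
\end{lemma}

\begin{proof}
The stabilizer $U_b$ of $b$ in $\cA^\times$ is a product over weights, taken up to sign and Galois conjugacy. If $-\gamma$ is not conjugate to $\gamma$, the factor is the general linear group of the $F_\gamma$-space $\n_\gamma$. Otherwise, since $\gamma\ne-\gamma$, it is a unitary group of that space, relative to a subfield of index two in $F_\gamma$.

Let $W$ be the orthogonal sum of three copies of $(\n,b)$, and let $U'$ be the corresponding product of general linear and unitary groups for $W$. The projective Weil representation can be linearized on such groups \cite[Chapter 3]{MVW}, \cite{Ku}. Let $\omega'$ be a linearization on $U'$, acting on $\Omega_b^{\otimes3}$. Every factor of $U'$ belongs to a space of dimension at least three, so its determinant one subgroup is isotropic and perfect. Thus every character of $U'$ factors through the determinants.

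As $p$ is odd, the sum of four squares is a sum of two hyperbolic planes over $\mathfrak O_F$. This identifies the fourth tensor power of $\Omega_b^{\otimes 3}$ with the Schr\"odinger model $C_c^\infty(W^2)$, on which ${\rm Sp}(W)$ acts by change of variables. So $\omega'^{\otimes4}$ is that action twisted by a character $\nu$ of $U'$.

Call $\omega'$ normalized if $\nu$ is trivial on all pro-$p$ subgroups. Twisting $\omega'$ by a character multiplies $\nu$ by the fourth power of that character. The range of each $\det_\gamma$ is the product of a pro-$p$ group and a discrete group without $p$-torsion. Hence normalized linearizations exist, and any two differ by a character of the stated form.

Let $u\in U_b$ act on the first summand of $W$. Then $\omega'(u)$ commutes with the Heisenberg groups of the other two summands, so $\omega'(u)=\omega_b(u)\otimes1\otimes1$. This defines a representation $\omega_b$ of $U_b$. Choose one form $b$ in each $\cA^\times$-orbit, and transport $\Omega_b$ and $\omega_b$ to the other forms in the orbit. This gives a system satisfying (1).

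For (2), the pro-$p$ group $U_{b_Z}\cap\cA_x^+$ acts trivially on $L_x/L_{x,+}$. By Schur's lemma it acts on $\eta_{x,Z}$ through a character $\varepsilon$. The subspace $(\eta_{x,Z}^{\otimes3})^{\otimes4}$ of $C_c^\infty(W^2)$ is the space of functions on $(L_x/L_{x,+})^6$, and change of variables by our group is trivial there. So $\varepsilon^4=\nu=1$. Since $p$ is odd, $\varepsilon=1$.
\end{proof}

We fix a normalized system.

\subsection{Intertwining theory for Heisenberg representations}\label{sec:Heis}

Let $Z\in C\in\Xi_x$. For $j\in J_x$, write $\log_xj=A+Y$ with $A\in\h_{x,r}$ and $Y\in L_x$. Let $j$ act on $\eta_{x,Z}$ as $(Y,\langle Z,A\rangle)$. By Lemma \ref{log}(1) this is an irreducible representation, and $J_{x,+}$ acts by $\chi_C$. The commutator pairing on $J_x/J_{x,+}\cong L_x/L_{x,+}$ is nondegenerate. So every representation of $J_x$ on which $J_{x,+}$ acts by $\chi_C$ is a multiple of $\eta_{x,Z}$.

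Let $Z'$ be another element of $C$. The operator $a=(\ad Z')^{-1}\ad Z$ on $\n$ lies in $\cA_x^+$ and is self-adjoint for $b_{Z'}$. It has a square root $a^{1/2}$ in the closure of the group that it generates, and $a^{1/2}b_Z=b_{Z'}$.

For any $u\in\cA_x^+$ with $ub_Z=b_{Z'}$, the operator $\Omega(u)$ gives a $J_x$-isomorphism $\eta_{x,Z}\to\eta_{x,Z'}$. By Lemma \ref{Weil}(2), it does not depend on $u$. These isomorphisms are therefore transitive. We use them to identify all the spaces $\eta_{x,Z}$, for $Z\in C$, with a single space $\eta_{x,C}$.

For $h\in H$, the operator $\Omega(\Ad h)$ now induces a map
$$\omega(h):\eta_{x,C}\to\eta_{hx,{}^hC}.$$
It is compatible with conjugation on the groups $J_x$, and it is multiplicative in $h$. On $H_{x,C}$ this is the representation $\omega$ used in \S\ref{sec:construction}. It is trivial on $H_{x,0+}$ by Lemma \ref{Weil}(2).

Suppose $C\in\Xi_x$ and $C'\in\Xi_y$ have a common element $Z$. Averaging over $L_{y,+}$ inside $\Omega_{b_Z}$ gives a map
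$$\theta_{y,x}:\eta_{x,C}\to\eta_{y,C'}.$$

\begin{lemma}\label{theta}
The map $\theta_{y,x}$ does not depend on $Z\in C\cap C'$. It satisfies $\omega(h)\theta_{y,x}=\theta_{hy,hx}\omega(h)$ for $h\in H$. The space $\Hom_{J_x\cap J_y}(\eta_{x,C},\eta_{y,C'})$ has dimension one and is spanned by $\theta_{y,x}$.
\end{lemma}

\begin{proof}
If $Z,Z'\in C\cap C'$, then $a^{1/2}$ lies in $\cA_x^+\cap\cA_y^+$. So $\Omega(a^{1/2})$ realizes the identifications at both points and respects averaging over $L_{y,+}$. This proves independence. Equivariance follows from Lemma \ref{Weil}(1).

By Lemma \ref{log}(2), the $(J_x\cap J_y)$-maps are the same as the maps that commute with $(L_x\cap L_y)\times F$. Let $\Omega'$ be the space of vectors in $\Omega_{b_Z}$ fixed by $L_{x,+}\cap L_{y,+}$. It is the part of \eqref{lattice} indexed by $(L_x+L_y)/L_x$. So, as a representation of $L_y\times F$, it is induced from the restriction of $\eta_{x,Z}$ to $(L_x\cap L_y)\times F$. The $L_{y,+}$-fixed subspace of $\Omega'$ is $\eta_{y,Z}$, which thus occurs in $\Omega'$ exactly once. Frobenius reciprocity gives the last assertion.
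\end{proof}

\subsection{Descent to $H$}\label{sec:descent}

In this subsection the center of $\bH$ need not be anisotropic, and $H_x$ is the stabilizer of $x\in\sB_\bH$. Let $(\pi,V)$ be a representation of $G$. For $C\in\Xi_x$, let $e_{x,C}$ be the projector onto the $\chi_C$-eigenspace $V_{x,C}$ of $J_{x,+}$. Put
$$M_{x,C}=\Hom_{J_x}(\eta_{x,C},V),\qquad M_x=\bigoplus_{C\in\Xi_x}M_{x,C}.$$
Then $V_{x,C}=M_{x,C}\otimes\eta_{x,C}$. An element $h\in H$ maps $M_x$ to $M_{hx}$ by $f\mapsto\pi(h)f\omega(h)^{-1}$. In particular $M_x$ is a representation of $H_x$, and $H_{x,r}$ acts on $M_{x,C}$ by $\chi_C$. For a generic datum we have
\begin{equation}\label{adj}
\Hom_K(\kappa(\rho),V)=\Hom_{H_{x,C}}(\rho_C,M_{x,C})=\Hom_{H_x}(\rho,M_x).
\end{equation}

\begin{proposition}\label{descent}
There is a representation $\sigma$ of $H$ such that $\sigma^{H_{x,r+}}\cong M_x$ as representations of $H_x$, for every $x\in\sB_\bH$.

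Suppose that $\pi$ is irreducible and supercuspidal and that $M_x\ne0$. Then the center of $\bH$ is anisotropic, and $\sigma$ has an irreducible supercuspidal subquotient with a nonzero $H_{x,r+}$-fixed vector.
\end{proposition}

\begin{proof}
{\it Step 1: transition maps.} Let $f\in M_{x,C}$ and $C'\in\Xi_y$. If $C\cap C'$ is empty, then $e_{y,C'}f=0$. Indeed, $\chi_C$ and $\chi_{C'}$ would otherwise agree on $H_{x,r}\cap H_{y,r}$, and the argument for \eqref{meet}, applied in $\h$, would make the cosets meet. In this case put $f_{C'}=0$. If the cosets do meet, Lemma \ref{theta} gives a unique $f_{C'}\in M_{y,C'}$ with
$$e_{y,C'}f=f_{C'}\theta_{y,x}.$$
Define $\Theta_{y,x}:M_x\to M_y$ by $\Theta_{y,x}f=\sum_{C'}f_{C'}$. These maps are $H$-equivariant, and $\Theta_{x,x}=1$.

\smallskip
{\it Step 2: nearby points.} Say that $y$ is near $x$ if the inclusions of (T3) hold for $G$ and $\g$ in depths $s$ and $r$. We claim that in this case
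\begin{equation}\label{near}
\Theta_{x,y}M_y=M_x^{H_{y,r+}},\qquad \Theta_{z,x}\Theta_{x,y}=\Theta_{z,y}\quad\text{for all }z\in\sB_\bH.
\end{equation}
We have $J_{x,++}\subset J_{y,++}\subset J_y\subset J_x$. By duality,
$$\h_{x,(-r)+}\subset\h_{y,(-r)+}\subset\h_{y,-r}\subset\h_{x,-r}.$$
So each $C'\in\Xi_y$ is a finite union of cosets $C\in\Xi_x$. As $C'$ varies, the cosets that occur are exactly those for which $\chi_C$ is trivial on $H_{y,r+}$.

Let $Z\in C\subset C'$. Then $\eta_{y,Z}$ is the space of $J_{y,++}$-fixed vectors in $\eta_{x,Z}$, and $\theta_{x,y}$ is the inclusion. We write it as $\theta^C_{x,y}$. The space $V_{y,C'}$ is fixed by $J_{x,++}$. It is stable under $H_{x,r}$, because that group is central in $J_x$ modulo $J_{x,++}$. Decomposing under $H_{x,r}$ gives
$$V_{y,C'}=\bigoplus_{C\subset C'}V_{x,C}^{J_{y,++}}=\bigoplus_{C\subset C'}M_{x,C}\otimes\theta^C_{x,y}(\eta_{y,C'}).$$
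Hence $\Theta_{x,y}$ is an isomorphism $f\mapsto\sum f_C$ from $M_{y,C'}$ onto $\bigoplus_{C\subset C'}M_{x,C}$, and $f=\sum f_C\theta^C_{x,y}$. This proves the first identity in \eqref{near}.

Let $C''\in\Xi_z$. If $C\subset C'$ does not meet $C''$, then $e_{z,C''}f_C=0$. If it does, compute inside $\Omega_{b_Z}$ for some $Z\in C\cap C''$. There $\theta^C_{x,y}$ is an inclusion, so $\theta_{z,x}\theta^C_{x,y}=\theta_{z,y}$. By Lemma \ref{theta}, the map $\theta_{z,y}$ depends only on $C'$ and $C''$, and not on $C$. When $C'$ meets $C''$, it follows that
$$e_{z,C''}f=\Big(\sum_C(f_C)_{C''}\Big)\theta_{z,y}.$$
When it does not, all these components vanish. This proves the second identity.

\smallskip
{\it Step 3: the representation $\sigma$.} The group $H$ acts on $\prod_{z\in\sB_\bH}M_z$. Define $\iota_xf=(\Theta_{z,x}f)_z$, and let $\sigma$ be the sum of the spaces $\iota_xM_x$. Each $\iota_x$ is injective and $H_x$-equivariant, and $h\iota_xM_x=\iota_{hx}M_{hx}$. So $\sigma$ is a smooth representation of $H$.

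Let $e_x$ be the projector onto the $H_{x,r+}$-fixed vectors in $\sigma$. If $y$ is near $x$, then \eqref{near} gives
$$\iota_yM_y=e_y\iota_xM_x\subset\iota_xM_x.$$
Therefore $e_{z'}\iota_zM_z\subset\iota_{z'}M_{z'}$ whenever one of the points $z,z'$ is near the other.

Now let $x$ and $y$ be arbitrary. By (T3) and compactness, we can subdivide $[x,y]$ by points $x=x_0,x_1,\dots,x_n=y$ so that, of any two consecutive points, one is near the other. By (T4) we have $e_{x_{i+1}}e_x=e_{x_{i+1}}e_{x_i}e_x$. Induction on $i$ gives $e_y\iota_xM_x\subset\iota_yM_y$. Hence $\sigma^{H_{y,r+}}=\iota_yM_y$, which is the first assertion. Comparing components at $y$, we also obtain
\begin{equation}\label{ey}
e_y\iota_xf=\iota_y\Theta_{y,x}f.
\end{equation}

\smallskip
{\it Step 4: cuspidality.} Let $\pi$ be irreducible and supercuspidal. Take a nonzero $f\in M_{x,C}$, and put $w=\iota_xf$. If $e_yw\ne0$, then by \eqref{ey} the finite-dimensional image of $f$ has nonzero projection to $V^{G_{y,r+}}$.

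Write $y=gy_0$ with $y_0$ in a fixed closed chamber. The groups $G_{y_0,r+}$ contain a common open subgroup. Since $\pi$ is admissible and has compactly supported matrix coefficients, $g$ is confined to a compact set. So the set of $y$ with $e_yw\ne0$ is bounded.

This set contains $zx$ for every central $z\in H$, so the center of $\bH$ is anisotropic. Also, the function $h\mapsto e_xhw=he_{h^{-1}x}w$ has compact support. Any irreducible quotient of the subrepresentation generated by $w$ therefore has a nonzero compactly supported matrix coefficient. It is supercuspidal, and the image of $w$ in it is a nonzero $H_{x,r+}$-fixed vector.
\end{proof}

\subsection{Passage to the simple factors}\label{sec:factors}

\begin{lemma}\label{factors}
If {\rm(P1)--(P4)} hold for each $\bG_i$, then they hold for $\bG$.
\end{lemma}

\begin{proof}
An isomorphism of groups matches their simple factors semilinearly. This gives (P1). The group $G$ acts on $\bG_\scn$, and the image of $G_{\scn,x}$ is normal in $G_x$. By Clifford theory and (P1), all constituents of the pullback of a permissible $\tau$ are products of permissible representations.

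A nonzero map as in (P2) yields a nonzero map between two such constituents. Hence $x_i=y_i$ for every $i$, which is (P2).

Let $\pi$ be irreducible and supercuspidal. Its pullback to $G_\scn$ has the same proper Jacquet modules as $\pi$, and these vanish. Since $G_\scn$ has finite center, the theorems of Harish-Chandra and Bernstein show that the pullback is a direct sum of irreducible supercuspidal representations \cite[Chapters IV, VI]{Re}. So it contains some $\boxtimes\,\tau_i$ with all $(x_i,\tau_i)$ permissible. The restriction $\pi|G_x$ is semisimple, and one of its irreducible summands contains $\boxtimes\,\tau_i$. This is (P3).

For (P4), some constituent of the pullback has a nonzero vector fixed by $G_{\scn,x}\cap G_{\scn,y,t+}$. That constituent is trivial on $G_{\scn,x,t+}$ by (P4) for the factors. By normality, so is the whole pullback.

Choose $\bT$ as in (T2). Each graded piece of the filtration of $\g$ at $x$ is spanned by ${\rm Lie}(T)$ and the image of $\g_\scn$. By successive approximation, $G_{x,t+}$ is the product of $T_{t+}$ and the image of $G_{\scn,x,t+}$. Since $T_{t+}\subset G_x\cap G_{y,t+}$, the given vector is fixed by $G_{x,t+}$. This subgroup is normal in $G_x$, so $\tau$ is trivial on it.
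\end{proof}

\subsection{Groups of type $A$}\label{sec:typeA}

We use the notations of \S\ref{sec:data}, and we recall two facts.
\begin{itemize}
\item[(A1)] Compact induction is a bijection from the $\tG$-conjugacy classes of types onto the isomorphism classes of irreducible supercuspidal representations of $\tG$. For ${\rm GL}_m(\Delta)$ this is \cite[Th\'eor\`eme 3.11]{MiS}, which builds on \cite{BK,SS}. For unitary groups with $p$ odd it is the main theorem of \cite{St}, together with the first theorem in the introduction of \cite{KSS}.
\item[(A2)] A type $(\cJ,\lambda)$ is built from a stratum $[\Lambda,n,0,\beta]$ that is null, simple or skew semisimple. The group $\cJ$ fixes the point $y$ attached to $\Lambda$. If $d$ is the normalized level of the stratum, then $d$ is the depth of $\ind_\cJ^{\tG}\lambda$, and $\lambda$ is trivial on $\tG_{y,d+}$. The lattice filtrations are identified with the Moy--Prasad filtrations in \cite{BL,Le}.
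\end{itemize}

\begin{lemma}\label{twist}
The set of types is stable under twisting by characters of $\tG/G$.
\end{lemma}

\begin{proof}
This is familiar for ${\rm GL}_n$ \cite[Appendix]{BK2}. We give an argument that also covers the other cases. Write $\det$ for the determinant or reduced norm.

First let $\xi\circ\det$ have depth greater than that of $\ind\lambda$. On the upper half of its filtration it is represented by a scalar $c$, which we take to be skew in the unitary case. Add $c$ to $\beta$ and to each term of a defining sequence for $\beta$. Since $c$ has smaller valuation than all of these, the resulting strata are again simple or skew semisimple. The centralizers and the differences of consecutive terms are unchanged, and so are the groups attached to the stratum.

The recursive definition of simple and semisimple characters \cite{BK,St05} refers only to these differences, to factorization through determinants, and to triviality on unipotent subgroups. So multiplication by $\xi\circ\det$ takes the characters for $\beta$ to characters for $\beta+c$. The conditions that define Heisenberg representations and $\beta$-extensions concern restriction, induction and intertwining, and they are preserved by twisting with a character of $\tG$. Thus $\lambda\otimes(\xi\circ\det)$ is a type, with the same depth zero factor as $\lambda$.

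Now let $\chi$ be any character of $\tG/G$. By (A1), $\ind(\lambda\otimes\chi)\cong\ind\lambda'$ for some type $\lambda'$. Choose a character $\chi'$ of $\tG/G$ of very large depth. Then $\lambda\otimes\chi\chi'$ and $\lambda'\otimes\chi'$ are types that induce the same representation. They are conjugate by (A1), so $\lambda\otimes\chi$ is conjugate to $\lambda'$.
\end{proof}

The set that defines $x_\lambda$ is unchanged by twisting. It is nonempty by (A2), applied to a twist of least depth. It is closed by (T3) and convex by (T4). It is bounded because an open subgroup fixes no point at infinity of the building. Thus $x_\lambda$ is defined and belongs to this set. It is invariant under twisting and equivariant under conjugation.

\begin{lemma}\label{typeA}
Statements {\rm(P1)--(P4)} hold for simple groups of type $A$.
\end{lemma}

\begin{proof}
An isomorphism between such groups comes from a semilinear isomorphism of the underlying algebras (respecting the involutions in the unitary case), or from an anti-isomorphism composed with inversion. The definition of types is preserved by isomorphisms. It is also preserved by passing to the opposite algebra via $g\mapsto g^{-1}$, which replaces $\beta$ by $-\beta$. A change of additive character only rescales $\beta$. This gives (P1).

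Let $(x,\tau)$ and $(y,\tau')$ come from types $\lambda$ and $\lambda'$. Let $\tilde\tau$ and $\tilde\tau'$ be the representations of $\tG_x$ and $\tG_y$ induced from these types. Suppose the finite-dimensional space $\Hom_{G_x\cap G_y}(\tilde\tau,\tilde\tau')$ is nonzero. The group $\tG_x\cap\tG_y$ acts on it through an open subgroup of the abelian group $\tG/G$, so there is an eigenvector. After twisting $\lambda$, as Lemma \ref{twist} allows, we may assume
$$\Hom_{\tG_x\cap\tG_y}(\tilde\tau,\tilde\tau')\ne0.$$
Then $\lambda$ and $\lambda'$ induce the same representation of $\tG$. By (A1), $\lambda'\cong{}^g\lambda$ for some $g\in\tG$. It follows that $y=gx$ and $\tilde\tau'\cong{}^g\tilde\tau$. So $g$ intertwines $\tilde\tau$. As $\tilde\tau$ induces irreducibly, $g\in\tG_x$, and $y=x$. This is (P2).

An irreducible supercuspidal representation $\pi$ of $G$ is a direct summand of the restriction of an irreducible representation $\tilde\pi$ of $\tG$ \cite[\S2]{Ta}. That restriction is a sum of conjugates of $\pi$, so $\tilde\pi$ is supercuspidal. By (A1), it is spanned by the $\tG$-translates of some $\tilde\tau$. One of these translates has nonzero projection to $\pi$. This gives (P3).

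Finally, suppose $\tau$ has a nonzero vector fixed by $G_x\cap G_{y,t+}$. Since $G\cap\tG_{y,t+}=G_{y,t+}$, the eigenvector argument gives a twist of $\tilde\tau$ with a nonzero vector fixed by $\tG_x\cap\tG_{y,t+}$. The representation of $\tG$ induced from that twist has depth at most $t$. So $d(\lambda)\le t$. The normal subgroup $G_{x,d(\lambda)+}$ of $\tG_x$ lies in $\ker\lambda$, so it acts trivially on $\tilde\tau$. This is (P4).
\end{proof}

\subsection{Disjointness and exhaustion}

We return to a simple group $\bG$ that is not of type $A$. By induction and Lemma \ref{factors}, statements (P1)--(P4) hold for every proper subgroup $\bH_Z$.

We first record the effect of the auxiliary choices. Replacing $\psi$ by $\psi(c\,\cdot)$, for a unit $c$, is compensated by replacing $Z$ by $c^{-1}Z$. By Lemma \ref{Weil}, changing the normalized system twists $\omega$ by a character $\prod\xi_\gamma\circ\det_\gamma\circ\Ad$ of $H$. This character is trivial on $H_{x,0+}$ and on the image of $H_\scn$. Twisting $\rho$ by its inverse therefore affects neither genericity nor permissibility. So the set of representations $\kappa(\rho)$ in Definition \ref{def:simple}(c) is independent of the choices, and (P1) follows by transport of structure.

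\begin{lemma}\label{inter}
Let $(\bH,x,C,\rho)$ and $(\bH',y,C',\rho')$ be generic data of the same depth, with $(x,\rho)$ and $(y,\rho')$ permissible. Use primes for the objects attached to the second datum, and suppose $\Hom_{K\cap K'}(\kappa,\kappa')\ne0$. Then $x=y$, and there are $j\in J_x$ and $j'\in J'_y$ with ${}^j\bH={}^{j'}\bH'$ and ${}^jC={}^{j'}C'$.
\end{lemma}

\begin{proof}
The characters $\chi_C$ and $\chi_{C'}$ agree on $J_{x,+}\cap J'_{y,+}$. The annihilator of $\fj_{x,+}$ is $\h_{x,(-r)+}+\n_{x,-s}$. By \eqref{meet}, there is an element
$$Z\in(C+\n_{x,-s})\cap(C'+\n'_{y,-s}).$$
By Lemma \ref{conj}, $Z\in{}^jC\cap{}^{j'}C'$ for some $j\in J_x$ and $j'\in J'_y$. Hence ${}^j\bH=\bH_Z={}^{j'}\bH'$.

Conjugating the two data by $j$ and $j'$ does not change $x$, $y$, $K$, $K'$ or the classes of $\kappa$ and $\kappa'$. So we may assume that $\bH=\bH'$ and that $C$ meets $C'$. After twisting $\rho'$, we may also assume that both data use the same normalized system.

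By Lemma \ref{theta}, a nonzero element of $\Hom_{K\cap K'}(\kappa,\kappa')$ has the form $A\otimes\theta_{y,x}$. By the same lemma, $\theta_{y,x}$ commutes with $H_{x,C}\cap H_{y,C'}$. Therefore $A$ is a nonzero element of
$$\Hom_{H_{x,C}\cap H_{y,C'}}(\rho_C,\rho'_{C'}).$$
By Mackey's formula, this space is a summand of $\Hom_{H_x\cap H_y}(\rho,\rho')$. Now (P2) for $\bH$ gives $x=y$. Then $C$ and $C'$ are cosets of the same lattice that meet, so they are equal.
\end{proof}

\begin{lemma}\label{P124}
Statements {\rm(P1)}, {\rm(P2)} and {\rm(P4)} hold for $\bG$.
\end{lemma}

\begin{proof}
We have already proved (P1). In case (a) of Definition \ref{def:simple}, put $r=0$. In all three cases, $\tau$ is trivial on $G_{x,r+}$. In cases (b) and (c), $\tau|G_{x,r}$ is a sum of characters $\chi_Z$ with $Z$ nondegenerate at $x$. In case (c) this is because $\ad\bar Z$ is not nilpotent, so every element of the coset has an eigenvalue of valuation $-r$.

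Suppose $\tau$ has a nonzero vector fixed by $G_x\cap G_{y,t+}$, with $0\le t<r$. Then one of these characters $\chi_Z$ is trivial on $G_{x,r}\cap G_{y,r}$. By \eqref{meet}, the coset $Z+\g_{x,(-r)+}$ meets $\g_{y,(-r)+}$, which is impossible. This proves (P4).

Now suppose $\Hom_{G_x\cap G_y}(\tau,\tau')\ne0$. The preceding paragraph shows that the two pairs have the same $r$.

Let $r=0$. If $x\ne y$, the image of $G_x\cap G_{y,0+}$ in $G_{x,0:0+}$ contains the unipotent radical of a proper parabolic subgroup. This contradicts the cuspidality of $\tau$.

Let $r>0$, and suppose that one of the pairs, say $(x,\tau)$, is as in (b). By \eqref{meet}, there is $Z\in\g_{x,-r}\cap\g_{y,-r}$ such that $\chi_Z|G_{x,r}$ occurs in $\tau$. This $Z$ is nondegenerate at $x$ and has $\bH_Z=\bG$. Lemma \ref{isolated} gives $x=y$.

Finally, suppose both pairs are as in (c). Then $\tau$ and $\tau'$ are summands of $\ind_K^{G_x}\kappa$ and $\ind_{K'}^{G_y}\kappa'$. By Mackey's formula, we can conjugate the data by elements of $G_x$ and $G_y$ so that $\Hom_{K\cap K'}(\kappa,\kappa')\ne0$. Lemma \ref{inter} gives $x=y$.
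\end{proof}

\begin{lemma}\label{P3}
Statement {\rm(P3)} holds for $\bG$.
\end{lemma}

\begin{proof}
Let $\pi$ be irreducible and supercuspidal, of depth $r$. If $r=0$, then $\pi$ contains a pair as in (a), by \cite[\S6]{MP}.

Let $r>0$, and choose $x$ such that $\pi$ has nonzero $G_{x,r+}$-fixed vectors. Since $G_{x,s+:r+}$ is abelian, $\pi$ contains a character $\chi_Z$ of $G_{x,s+}$ with $Z\in\g_{x,-r}$.

This $Z$ is nondegenerate at $x$. Indeed, suppose an element $Z'$ of its coset lies in $\g_{y,(-r)+}$. For $z\in[x,y]$ close to $x$, and different from $x$ if $y\neq x$, we have $Z'\in\g_{z,(-r)+}$ and $G_{z,r}\subset G_{x,r}$. Then $\pi$ has a nonzero $G_{z,r}$-fixed vector, so its depth is less than $r$.

If $\bH_Z=\bG$, then $\pi$ contains a pair as in (b). Otherwise, put $\bH=\bH_Z$. By Lemma \ref{HZ}, $x$ lies in $\sB_\bH$ and $Z$ belongs to a generic coset. So $M_x\ne0$. By Proposition \ref{descent}, the center of $\bH$ is anisotropic, and $\sigma$ has an irreducible supercuspidal subquotient $\sigma_0$ with a nonzero $H_{x,r+}$-fixed vector.

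By (P3) for $\bH$, the representation $\sigma_0$ contains a permissible pair $(x',\rho)$. The space of $\sigma_0$ is spanned by vectors fixed by the groups $H_{y,r+}$. Projecting onto $\rho$, we find a point $y$ for which $\rho$ has a nonzero vector fixed by $H_{x'}\cap H_{y,r+}$. By (P4) for $\bH$, $\rho$ is trivial on $H_{x',r+}$.

Since $H_{x'}$ is compact, $\rho$ occurs in $\sigma^{H_{x',r+}}\cong M_{x'}$. So $\rho$ belongs to a generic datum, and $\pi$ contains $\kappa(\rho)$ by \eqref{adj}. An irreducible summand of $\pi|G_{x'}$ that contains $\kappa(\rho)$ gives a pair as in (c).
\end{proof}

\subsection{Irreducibility of $\pi(\rho)$}

\begin{lemma}\label{irred}
Let $(\bH,x,C,\rho)$ be a generic datum with $(x,\rho)$ permissible. If $p$ is good for $\bG$, then $\ind_K^G\kappa(\rho)$ is irreducible.
\end{lemma}

\begin{proof}
Let $g$ intertwine $\kappa(\rho)$. Apply Lemma \ref{inter} to the datum and its conjugate by $g$. After changing $g$ within $J_xgJ_x$, we may assume that $g$ fixes $x$, $\bH$ and $C$. It suffices to show that $g\in H$.

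Take $Z\in C$, and choose $\bT\subset\bH_E$ as in the proof of Lemma \ref{HZ}. The group $\bH(E)_{x,0}$ is transitive on the apartments of $\bH_E$ that contain $x$. So $g=hn$, where $h\in\bH(E)_{x,0}$ and $n$ normalizes $\bT$ and fixes $x$.

The element $g$ acts on $\bar\g$ by an automorphism that fixes $\bar Z$, and hence fixes $\bar Z_s$. The element $h$ acts through $\mathsf H$, so it also fixes $\bar Z_s$. Thus the image of $n$ in the Weyl group fixes $\bar Z_s$.

A good prime is not a torsion prime for the simply connected group $\sG$. By Steinberg's theorem \cite[3.14]{Ste}, the centralizer of $\bar Z_s$ in $\sG$ is connected. So the image of $n$ lies in the Weyl group of $\Psi$. Hence $n\in\bH(E)$ and $g\in H$.
\end{proof}

\section{The connection with Yu's construction}\label{sec:Yu}

Suppose that $\bH$ is a twisted Levi subgroup and that $\chi_C|H_{x,r}$ is the restriction of a generic character of $H$. Then $H_{x,C}=H_x$, and $J_x$ and $\eta_{x,C}$ are the group and the Heisenberg representation in one step of Yu's construction. Both $\omega$ and Yu's finite Weil representation implement the conjugation action on $\eta_{x,C}$. By Schur's lemma, they differ by a character of $H_x$.

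With our choice of $\omega$, the operator $\theta_{y,x}$ is exactly equivariant. The corresponding statements for the untwisted finite Weil representation, \cite[Proposition 14.1 and Theorem 14.2]{Yu}, are false in general \cite[\S4]{F2}. We have not used them.

Under (H), Theorem \ref{main}(2) shows that our list contains all the irreducible supercuspidal representations constructed in \cite{Yu,H,FS}. Those papers also produce representations in cases that (H) excludes, and we say nothing about those cases. The obstacles there are as follows.
\begin{itemize}
\item For $G_2$ with $p=3$, the invariant form is degenerate modulo $p$. The roots whose coroots are killed by a linear form on ${\rm Lie}(\mathsf T)$ can be the short roots, and these do not form a closed subsystem.
\item For $E_6$ with $p=3$, the prime divides the order of the center. Then $\g$ cannot be identified with its dual compatibly with the filtrations, and the proof of Lemma \ref{isolated} does not apply. The groups $E_7$ and $E_8$ inherit this problem through their subgroups of type $E_6$.
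\item For wild triality forms, (T1) and (T2) are not available over a splitting field.
\item For $p=2$, the logarithm, the square root in \S\ref{sec:Heis} and Lemma \ref{HZ}(4) all fail, and (A1) is not available for unitary groups.
\end{itemize}

\begin{thebibliography}{MVW}\small

\bibitem[Ad]{Ad} J.~D. Adler, {\it Refined anisotropic $K$-types and supercuspidal representations}, Pacific J. Math. 185 (1998).

\bibitem[Bo]{Bo} A. Borel, {\it Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem[BL]{BL} P. Broussous and B. Lemaire, {\it Building of ${\rm GL}(m,D)$ and centralizers}, Transform. Groups 7 (2002).

\bibitem[BK1]{BK} C.~J. Bushnell and P.~C. Kutzko, {\it The admissible dual of ${\rm GL}(N)$ via compact open subgroups}, Ann. of Math. Stud. 129, 1993.

\bibitem[BK2]{BK2} C.~J. Bushnell and P.~C. Kutzko, {\it The admissible dual of ${\rm SL}(N)$, I}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).

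\bibitem[CGP]{CGP} B. Conrad, O. Gabber and G. Prasad, {\it Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.

\bibitem[DF]{DF} J.-F. Dat and J. Fintzen, {\it Parametrization and reduction to depth zero of $\overline{\mathbb Z}[1/p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.

\bibitem[F1]{F1} J. Fintzen, {\it Types for tame $p$-adic groups}, Ann. of Math. 193 (2021).

\bibitem[F2]{F2} J. Fintzen, {\it On the construction of tame supercuspidal representations}, Compos. Math. 157 (2021).

\bibitem[FK]{FK} J. Fintzen and T. Kaletha, {\it Supercuspidal representations and types via double covers and the Fourier--Weil representation}, arXiv:2611.31396.

\bibitem[FKS]{FKS} J. Fintzen, T. Kaletha and L. Spice, {\it A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. 172 (2023).

\bibitem[FS]{FS} J. Fintzen and D. Schwein, {\it Construction of tame supercuspidal representations in arbitrary residue characteristic}, arXiv:2501.18553.

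\bibitem[H]{H} J. Hakim, {\it Constructing tame supercuspidal representations}, Represent. Theory 22 (2018); arXiv:1701.07533.

\bibitem[HM]{HM} R. Howe and A. Moy, {\it Hecke algebra isomorphisms for ${\rm GL}_n$ over a $p$-adic field}, J. Algebra 131 (1990).

\bibitem[J]{J} J.~C. Jantzen, {\it Nilpotent orbits in representation theory}, in Lie Theory, Progr. Math. 228, 2004.

\bibitem[JW]{JW} S. Johnson and M.~H. Weissman, {\it Types and collapse for cuspidal representations of groups acting on trees}, arXiv:2607.27590.

\bibitem[KP]{KP} T. Kaletha and G. Prasad, {\it Bruhat--Tits theory: a new approach}, Cambridge Univ. Press, 2023.

\bibitem[Ki]{Kim} J.-L. Kim, {\it Supercuspidal representations: an exhaustion theorem}, J. Amer. Math. Soc. 20 (2007).

\bibitem[Ku]{Ku} S.~S. Kudla, {\it Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).

\bibitem[KSS]{KSS} R. Kurinczuk, D. Skodlerack and S. Stevens, {\it Endo-parameters for $p$-adic classical groups}, Invent. Math. 223 (2021); arXiv:1611.02667.

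\bibitem[Le]{Le} B. Lemaire, {\it Comparison of lattice filtrations and Moy--Prasad filtrations for classical groups}, J. Lie Theory 19 (2009).

\bibitem[LNY]{LNY} B. Liu, S. Nie and Z. Yu, {\it A geometric construction of supercuspidal representations}, arXiv:2610.34326.

\bibitem[MeS]{MS} R. Meyer and M. Solleveld, {\it Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).

\bibitem[MiS]{MiS} A. M\'inguez and V. S\'echerre, {\it Types modulo $\ell$ pour les formes int\'erieures de ${\rm GL}_n$ sur un corps local non archim\'edien}, Proc. London Math. Soc. 109 (2014).

\bibitem[MVW]{MVW} C. M\oe glin, M.-F. Vign\'eras and J.-L. Waldspurger, {\it Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, 1987.

\bibitem[MP]{MP} A. Moy and G. Prasad, {\it Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).

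\bibitem[RY]{RY} M. Reeder and J.-K. Yu, {\it Epipelagic representations and invariant theory}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Re]{Re} D. Renard, {\it Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es 17, Soc. Math. France, 2010.

\bibitem[SS]{SS} V. S\'echerre and S. Stevens, {\it Repr\'esentations lisses de ${\rm GL}_m(D)$, IV: repr\'esentations supercuspidales}, J. Inst. Math. Jussieu 7 (2008).

\bibitem[Sk]{Sk} D. Skodlerack, {\it Cuspidal irreducible complex or $l$-modular representations of quaternionic forms of $p$-adic classical groups for odd $p$}, arXiv:1907.02922.

\bibitem[Ste]{Ste} R. Steinberg, {\it Torsion in reductive groups}, Adv. Math. 15 (1975).

\bibitem[St1]{St05} S. Stevens, {\it Semisimple characters for $p$-adic classical groups}, Duke Math. J. 127 (2005).

\bibitem[St2]{St} S. Stevens, {\it The supercuspidal representations of $p$-adic classical groups}, Invent. Math. 172 (2008).

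\bibitem[Tad]{Ta} M. Tadi\'c, {\it Notes on representations of non-Archimedean ${\rm SL}(n)$}, Pacific J. Math. 152 (1992).

\bibitem[Tak]{Tak} Y. Takaya, {\it Characteristic-free approaches around Yu's construction}, arXiv:2605.03638.

\bibitem[W]{W} M.~H. Weissman, {\it An induction theorem for groups acting on trees}, Represent. Theory 23 (2019).

\bibitem[Yu]{Yu} J.-K. Yu, {\it Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).

\end{thebibliography}

\end{document}
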